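\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eup}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\DD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title[Maximal determinants for almost all orders]
{Hadamard's maximal determinant problem for almost all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\DD(n)$ be the largest determinant of an $n\times n$ matrix with entries $\pm1$. We determine $\DD(n)$ asymptotically for all $n$ outside a set of density zero: according to the residue of $n$ modulo $4$, it is asymptotic to the upper bound of Hadamard, of Barba, of Ehlich and Wojtas, or of Ehlich. The proof writes a nearly extremal matrix as a sum of Hadamard matrices and distributes the summands over the parallel classes of a net.
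\end{abstract}

\maketitle

\section{Introduction}

The discrete Macdonald--Mehta integrals of Brent, Krattenthaler and Warnaar \cite{BKW} descend from the two sums
\begin{gather*}
\sum_{k}\abs{k}\binom{2n}{n+k}=n\binom{2n}{n},\\
\sum_{k,l}\abs{k^2-l^2}\binom{2n}{n+k}\binom{2n}{n+l}=2n^2\binom{2n}{n}^2 .
\end{gather*}
Brent, Osborn and Smith \cite{BOS} needed these for a question raised by Hadamard in 1893: what is the largest determinant $\DD(n)$ of a \emph{sign matrix} (a matrix with entries $\pm1$) of order $n$? It is this question that concerns us here.

Let $d\in\{0,1,2,3\}$ be the residue of $n$ modulo $4$. For each $d$ there is a classical upper bound on $\DD(n)$. The four bounds, proofs of which may be found in \cite{BEHO}, are listed in Table~\ref{Table_bounds}. Each is asymptotic to $\kappa_d\,n^{n/2}$.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{clll}
$d$ & bound on $\DD(n)^2$ & due to & $\kappa_d$\\
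\hline
$0$ & $n^n$ & Hadamard & $1$\\
$1$ & $(2n-1)(n-1)^{n-1}$ & Barba & $(2/\eup)^{1/2}$\\
$2$ & $(2n-2)^2(n-2)^{n-2}$ & Ehlich, Wojtas & $2/\eup$\\
$3$ & $\frac{4\cdot 11^6}{7^7}\,n(n-1)^6(n-3)^{n-7}$ & Ehlich
& $2\cdot 11^3\,7^{-7/2}\eup^{-3/2}$\\
\hline\\
\end{tabular}
\caption{The four upper bounds (the last for $n\geq 63$)}\label{Table_bounds}
\end{table}

Much less is known from below. The first three bounds are attained infinitely often, but the known orders form a set of density zero, even for $d=0$; see \cite{BEHO,LG,EKLO}. For $d=3$ the best infinite family in the literature reaches $0.48$ of Ehlich's bound \cite{BEHO}. Call $h$ a \emph{Hadamard order} if there is a Hadamard matrix of order $h$. The lower bounds of \cite{BOS} decay exponentially in the distance from $n$ down to the nearest Hadamard order. If the Hadamard conjecture is assumed, they give $\DD(n)>(2/\pi\eup)^{d/2}n^{n/2}$. For $d=3$ this constant is $0.1133\ldots$, whereas $\kappa_3=0.6545\ldots$.

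We show unconditionally that all four upper bounds are asymptotically correct for almost every $n$.

\begin{theorem}\label{Thm_main}
Let $\eps>0$ and $A>0$. For all but $O_{\eps,A}(x/\log^A x)$ positive integers $n\leq x$ we have
\[
\DD(n)\geq(\kappa_d-\eps)\,n^{n/2},\qquad\text{where } n\equiv d\pmod 4 .
\]
Hence $\DD(n)\sim\kappa_d\,n^{n/2}$ as $n\to\infty$ through a set of density one.
\end{theorem}

In particular, the inequality $\DD(n)\geq\frac12 n^{n/2}$, conjectured by Rokicki et al.\ (see \cite{BOS}), holds for almost all $n$. We have not been able to remove the exceptional set.

Section~\ref{Sec_systems} introduces the objects we work with, namely nearly extremal matrices written as sums of a bounded number of nearly orthogonal sign matrices. In Section~\ref{Sec_nets} we give two operations on them. One multiplies the order by a square, and the other allows a small additive correction. The first needs an auxiliary matrix, whose construction for odd primes in Section~\ref{Sec_frames} is the heart of the paper. Section~\ref{Sec_nt} contains the number theory. In Section~\ref{Sec_proof} we supply the initial matrices and prove Theorem~\ref{Thm_main}, and Section~\ref{Sec_disc} lists what remains open.

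Several of our tools have precursors. Hadamard matrices built from the parallel classes of a net are due to Goethals and Seidel \cite{GS} and, as bent functions, to Dillon \cite{Dillon}. Lemma~\ref{Lem_shift} is an approximate relative of Miyamoto's construction \cite{Miyamoto}. Functions with values in signed permutation matrices come from Craigen \cite{Craigen}. We learnt the greedy use of Golay lengths in Lemma~\ref{Lem_Golay} from Young \cite{Young}, who refers to Mark \cite{Mark}. Young constructs $n-O(n^{3/4})$ orthogonal sign vectors of every length $n\equiv0\pmod 4$, and his method of balancing the spectra of commuting matrices is also behind Proposition~\ref{Prop_frame}.

\section{Nearly extremal matrices}\label{Sec_systems}

Throughout, $\|\cdot\|$ is the Frobenius norm, $J$ is an all-ones matrix, $\one$ is an all-ones column and $1_E$ is the indicator function of a set $E$. A \emph{row product} of a sign matrix is the product of the entries in a row, and similarly for columns.

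\subsection{Singular values}

Define the multisets
\[
\Sigma_0=\emptyset,\quad \Sigma_1=\{2\},\quad \Sigma_2=\{2,2\},\quad
\Sigma_3=\{\tfrac{11}{7},\tfrac{11}{7},\tfrac{11}{7},\tfrac{11}{7},\tfrac{11}{7},\tfrac{11}{7},\tfrac47\}.
\]
Then $\sum_{s\in\Sigma_d}(s-1)=d$ and $\kappa_d^2=\eup^{-d}\prod_{s\in\Sigma_d}s$. For a real square matrix $M$ of order $m$ and $w>0$, put
\[
\dist_d(M;w):=\min_U\big\|w^{-1/2}M-U\big\|,
\]
where $U$ runs over the matrices whose squared singular values are the elements of $\Sigma_d$ together with $m-\abs{\Sigma_d}$ ones. This is invariant under orthogonal equivalence, and with $t=(w/w')^{1/2}$ we have
\begin{subequations}\label{Eq_dist}
\begin{align}
\dist_d(M\oplus M';w)^2&\leq\dist_d(M;w)^2+\dist_0(M';w)^2,\label{Eq_sum}\\
\dist_d(M+E;w)&\leq\dist_d(M;w)+w^{-1/2}\|E\|,\label{Eq_pert}\\
\dist_d(M;w')&\leq t\dist_d(M;w)+\abs{t-1}\sqrt{m+3}.\label{Eq_scale}
\end{align}
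\end{subequations}

\begin{lemma}\label{Lem_det}
If $M$ is a sign matrix of order $n$ and $\dist_d(M;n)\leq\eps\leq\frac12$, then $\abs{\det M}=(\kappa_d+O(\eps))\,n^{n/2}$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the singular values of $n^{-1/2}M$, and set $f(\sigma)=\log\sigma^2-\sigma^2+1$. Since $\sum\sigma_i^2=n$, we have $\log(n^{-n}\det M^2)=\sum f(\sigma_i)$. By Mirsky's inequality \cite{Mirsky}, the ordered singular values $\upsilon_i$ of the minimising $U$ satisfy $\sum(\sigma_i-\upsilon_i)^2\leq\eps^2$. As $f(1)=f'(1)=0$, the terms with $\upsilon_i=1$ contribute $O(\eps^2)$. The others contribute $\log\kappa_d^2+O(\eps)$.
\end{proof}

\subsection{Cores and systems}

Fix $d$. A \emph{core} of order $N$ and width $j\leq N$ is a triple $(S,Y,Z)$ of sign matrices of sizes $N\times N$, $N\times j$ and $j\times N$. Its \emph{error} is
\[
\dist_d\left(\begin{pmatrix}S&Y\\Z&0\end{pmatrix};N\right).
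\]
For odd $r\geq3$, an \emph{$r$-system} is a core together with sign matrices $A_1,\dots,A_r$ such that
\[
S=A_1+\dots+A_r .
\]
Its \emph{defect} is $\max_i\dist_0(A_i;N)$. Thus the defect is $0$ precisely when all the $A_i$ are Hadamard matrices. A sign matrix is \emph{balanced} if all its row products are equal and all its column products are equal.

\begin{lemma}\label{Lem_lattice}
Let $N\geq4$ be a Hadamard order. Every balanced sign matrix $S$ of order $N$ is a sum of an odd number $r\geq 3$ of Hadamard matrices.
\end{lemma}

\begin{proof}
Hadamard matrices of order $N$ are balanced, because two rows, or two columns, differ in $N/2$ places. Negating a column changes the row products but not the column products, and vice versa. So some Hadamard matrix $A$ has the same row and column products as $S$. All row and column sums of the integer matrix $(S-A)/2$ are then even.

Let $\mathcal L$ be the additive group generated by all $(A'-A'')/2$ with $A',A''$ Hadamard, and let $e_i$ be the standard unit vectors. Every sign vector $x$ is row $i$ of some Hadamard matrix. Negating that row shows that $e_ix^t\in\mathcal L$, so $\mathcal L$ contains all matrices with even entries. Every pair of orthogonal sign vectors occurs as rows $i,i'$ of some Hadamard matrix. Interchanging them shows that, modulo $2$, the group $\mathcal L$ contains $(e_i+e_{i'})z^t$ for every $z$ of weight $N/2$. Hence it contains all $(e_i+e_{i'})(e_k+e_{k'})^t$. These span the matrices over $\F_2$ with zero row and column sums, so $(S-A)/2\in\mathcal L$. Finally, $r\geq3$ can be ensured by adding $A-A$.
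\end{proof}

\begin{lemma}\label{Lem_flip}
Let $S$ be a sign matrix of even order. Suppose that all but $a$ of its row products are equal, and all but $b$ of its column products are equal. Then $S$ can be balanced by negating at most $a+b+1$ entries.
\end{lemma}

\begin{proof}
The product of all entries is $(-1)^a=(-1)^b$. Negate the first entry of each deviating row, and then the first entry of each deviating column. If $a$ is odd, also negate the entry $(1,1)$.
\end{proof}

\section{Two operations on systems}\label{Sec_nets}

Fix an odd $r\geq3$. Choose signs $s_1,\dots,s_r$ with sum $1$. Choose also an $r\times r$ matrix $(\tau_{ic})$ with zero diagonal, entries $\pm1$ elsewhere, and zero row and column sums, for example a suitable circulant.

A \emph{net} of order $u$ is an abelian group $G$ of order $u^2$ with subgroups $L_1,\dots,L_r$ of order $u$ that pairwise meet in $\{0\}$. For a subgroup $L$, let $R_L=(1_L(x-y))_{x,y\in G}$, and let $L^\perp$ be the set of characters trivial on $L$. Then $R_{L_c}$ has eigenvalue $u$ on $L_c^\perp$ and $0$ on the other characters. Distinct $L_c^\perp$ share only the trivial character.

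A \emph{frame} of block size $N$ for the net is a matrix $B$ made up of $N\times N$ blocks $B_{xy}$, $x,y\in G$, such that
\begin{enumerate}
\item $B_{xy}=0$ if $x-y\in\bigcup_cL_c$, and $B_{xy}$ is a sign matrix otherwise;
\item $BB^t=B^tB=u^2N\,\Pi\otimes I_N$, where $\Pi$ is the orthogonal projection onto the span of the characters outside $\bigcup_cL_c^\perp$.
\end{enumerate}

For example, let $q>r$ be a power of two, and let the $L_c$ be lines through $0$ in $\F_q^2$. The other $q+1-r$ lines through $0$ can be arranged in pairs $(K_\nu,K'_\nu)$. If $H$ is a Hadamard matrix of order $N$, then
\begin{equation}\label{Eq_binary}
B=\sum_\nu(R_{K_\nu}-R_{K'_\nu})\otimes H
\end{equation}
is a frame.

\begin{lemma}[Inflation]\label{Lem_inflate}
Suppose we are given an $r$-system of order $N$, width $j$, error $\eps$ and defect $\eta$, and a frame of block size $N$ for a net of order $u$. Then there is an $r$-system of order $u^2N$ and width $j$ with error at most $\eps+\sqrt{ru}\,\eta$ and defect at most $\sqrt{ru}\,\eta$.
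\end{lemma}

\begin{proof}
Put
\begin{equation}\label{Eq_Ci}
C_i=R_{L_i}\otimes A_i+\sum_c\tau_{ic}R_{L_c}\otimes A_1,\qquad A_i'=s_iB+C_i,
\end{equation}
so that
\[
S':=\sum_iA'_i=B+\sum_cR_{L_c}\otimes A_c .
\]
The diagonal blocks of $A'_i$ and $S'$ are $A_i$ and $S$, and each off-diagonal block comes from exactly one term. Hence these are sign matrices. Let $Y'=\one\otimes Y$ and $Z'=\one^t\otimes Z$.

Now decompose by the characters of $G$. The trivial character together with the border gives $u\left(\begin{smallmatrix}S&Y\\Z&0\end{smallmatrix}\right)$. The non-trivial characters in $L_c^\perp$ give $u-1$ copies of $uA_c$. What remains is $u\sqrt N$ times an orthogonal matrix. In the same way $A_i'$ splits into $uA_i$, a further $r(u-1)$ blocks of the form $\pm uA_c$, and the same orthogonal part up to sign. Both bounds follow from \eqref{Eq_sum}.
\end{proof}

\begin{lemma}[Shifting]\label{Lem_shift}
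Suppose we are given an $r$-system of order $N$, width $j$, error $\eps$ and defect $\eta$. Let $q>r$ be a power of two. For $1\leq\nu\leq(q+1-r)/2$, let $b_\nu\geq0$ be such that $N+b_\nu$ is a Hadamard order, and assume that $b:=\sum b_\nu\leq N$. Then there is an $r$-system of width $j$ and order
\[
N'=q^2N+2(q-1)b
\]
with error at most $\eps+O_q\big(\eta+(b+j)/\sqrt N\big)$ and defect $O_q\big(\eta+b/\sqrt N\big)$.
\end{lemma}

\begin{proof}
We use the net in $\F_q^2$. Let
$H_\nu=\left(\begin{smallmatrix}P_\nu&Y_\nu\\Z_\nu&T_\nu\end{smallmatrix}\right)$
be a Hadamard matrix of order $N+b_\nu$, with $P_\nu$ of order $N$. Let $X_\nu$ be the sign matrix whose $2(q-1)$ columns are the non-trivial characters in $K_\nu^\perp\cup K_\nu'^\perp$. Then $(R_{K_\nu}-R_{K'_\nu})X_\nu=qX_\nu D_\nu$, where $D_\nu$ is diagonal with entries $\pm1$. Form the matrix
\[
\tilde B=\begin{pmatrix}
\sum_\nu(R_{K_\nu}-R_{K'_\nu})\otimes P_\nu&\big(X_\nu D_\nu\otimes Y_\nu\big)_\nu\\[2pt]
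\big(X_\nu^t\otimes Z_\nu\big)_\nu&\bigoplus_\nu qI_{2(q-1)}\otimes T_\nu
\end{pmatrix}
\]
of order $N'$. In the basis of normalised characters, $\tilde B$ vanishes on the characters in $\bigcup L_c^\perp$, and each column of $X_\nu$ gives a direct summand equal to $qH_\nu$ up to signs of rows.

Let $B$ arise from $\tilde B$ by replacing the lower right corner by $J$. Then $\|B-\tilde B\|=O_q(b)$. With $C_i$ as in \eqref{Eq_Ci}, put $A_i'=s_iB+(C_i\oplus0)$ and $S'=\sum A'_i$. As before, these are sign matrices. Let $Y'$ and $Z'$ be $\one\otimes Y$ and $\one^t\otimes Z$, extended by ones. The extension has norm $O_q(\sqrt{bj})$.

If we had used $\tilde B$ and extended by zeros, the matrices would split as in the previous proof, with the copies of $qH_\nu$ in place of the orthogonal part. Since $\dist_0(qH_\nu;q^2N)=O(b/\sqrt N)$, the bounds follow from \eqref{Eq_dist}.
\end{proof}

\section{Frames for odd primes}\label{Sec_frames}

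For odd $p$ the plane $\F_p^2$ has an even number of lines through $0$, so \eqref{Eq_binary} has no analogue. We get around this by adjoining a $2$-group of bounded size.

\subsection{Profiles}

A \emph{profile} on a finite abelian group $G$ is a pair $(E,\Phi)$, where $E=-E$ is a subset of $G$ and $\Phi$ is a function on the dual group $\hat G$. We call $E$ the \emph{support} and $\Phi$ the \emph{spectrum}. The profile is \emph{realisable with depth $k$ and degree $\rho$} if there is a function $F$ on $G\times\Z_2^k$ whose values are $\rho\times\rho$ signed permutation matrices on $E\times\Z_2^k$ and zero elsewhere, and whose Fourier transform satisfies
\[
\hat F(\xi,\xi')\hat F(\xi,\xi')^*=2^k\Phi(\xi)I
\qquad\text{for all $\xi\in\hat G$, $\xi'\in\hat\Z_2^k$}.
\]
All degrees will be powers of two. A function $f\colon G\to\{0,\pm1\}$ with symmetric support realises its support and the spectrum $\abs{\hat f}^2$ with depth $0$ and degree $1$.

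\begin{lemma}\label{Lem_rules}
Let $(E,\Phi)$ and $(E',\Phi')$ be realisable with depths $k,k'$ and degrees $\rho,\rho'$.
\begin{enumerate}
\item The product $(E\times E',\Phi\otimes\Phi')$ is realisable with depth $k+k'$ and degree $\rho\rho'$.
\item If $k=k'$ and $E\cap E'=\emptyset$, then the union $(E\cup E',\Phi+\Phi')$ is realisable with depth $k$ and degree $2\rho\rho'$.
\item If $k=k'$ and $E=E'$, then the mean $(E,\frac12(\Phi+\Phi'))$ is realisable with depth $k+1$ and degree $2\rho\rho'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take $F\otimes F'$. For (2) put $F^*(x)=F(-x)^t$, which has the same support as $F$ and Fourier transform $\hat F^*$, and take
\[
\begin{pmatrix}F\otimes I&I\otimes F'\\-I\otimes F'^*&F^*\otimes I\end{pmatrix}.
\]
The cross terms cancel because $\hat F\otimes I$ and $I\otimes\hat F'$ commute. For (3), place $F$ and $F'$ on the two cosets of $G\times\Z_2^k$ in $G\times\Z_2^{k+1}$ and use the same matrix.
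\end{proof}

Taking the mean of a profile with itself raises its depth, so the condition $k=k'$ can always be arranged.

\begin{lemma}\label{Lem_Golay}
For odd $m$, the profile $(\Z_m\setminus\{0\},m-1)$ on $\Z_m$ is realisable with depth $1$ and degree $m^{o(1)}$.
\end{lemma}

\begin{proof}
For each $l=2^a10^b$ there is a Golay pair, that is, two sign sequences $f,f'$ of length $l$ with $\abs{\hat f}^2+\abs{\hat f'}^2=2l$; see \cite{Turyn}. Since $\log_210$ is irrational, the ratio of consecutive such $l$ tends to $1$. Greedy subtraction therefore writes $(m-1)/2$ as a sum of $o(\log m)$ numbers $2l$ and at most one $1$. So $\{1,\dots,(m-1)/2\}$ is tiled by the supports of $o(\log m)$ functions $f$ with values in $\{0,\pm1\}$ such that $\sum\abs{\hat f}^2=(m-1)/2$. The two functions $f\pm f^*$ have the same symmetric support, and their mean has spectrum $2\abs{\hat f}^2$. Take the union of these means.
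\end{proof}

\subsection{The construction}

\begin{proposition}\label{Prop_frame}
Fix a power of two $q\geq2r$. For each prime $p>r$ there is a net $(G,L_1,\dots,L_r)$ of order $q^2p$ such that the profile
\begin{equation}\label{Eq_target}
\Big(G\setminus\bigcup_cL_c,\ \abs{G}\big(1-1_{\bigcup_c L_c^\perp}\big)\Big)
\end{equation}
is realisable with bounded depth and degree $p^{o(1)}$.
\end{proposition}

\begin{proof}
Let $V=\F_q^2$ and $m=q^2$, and let $\ell_1,\dots,\ell_r$ be lines through $0$ in $V$. Put $\La=\bigcup\ell_c$ and $\hat\La=\bigcup\ell_c^\perp$, and let $\Omega$ and $\hat\Omega$ be their complements in $V$ and $\hat V$. Then
\[
\la:=\abs{\La}=\abs{\hat\La}=r(q-1)+1\leq m/2,\qquad
\omega:=\abs{\Omega}=\abs{\hat\Omega}=m-\la .
\]
As in \eqref{Eq_binary}, there is a function $\beta\colon V\to\{0,\pm1\}$ with support $\Omega$ and spectrum $m1_{\hat\Omega}$.

Let $P=\F_p^2$, with coordinate axes $a_1,a_2$, and let $k_1,\dots,k_r$ be further lines through $0$. Write $a_i^\circ$ for $a_i\setminus\{0\}$, and $\hat a_i^\circ$ for the set of non-trivial characters in $a_i^\perp$. Our net is
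\[
G=V\times V\times P,\qquad L_c=\ell_c\times\ell_c\times k_c .
\]
We shall give $2m$ tilings of $G\setminus\bigcup L_c$ by supports of realisable profiles, called \emph{tiles}, such that all the spectra add up to $2m$ times the spectrum in \eqref{Eq_target}. The number of tiles is bounded and $2m$ is a power of two. The proposition then follows from boundedly many applications of Lemma~\ref{Lem_rules}.

\smallskip
\textsc{Step 1}: \emph{The tiles.}
The plane $P$ is the disjoint union of the four \emph{cells} $\{0\}$, $a_1^\circ$, $a_2^\circ$ and $(\F_p^*)^2$. By Lemmas~\ref{Lem_rules} and~\ref{Lem_Golay}, if $E$ is a union of cells, then the profile $[E]:=(E,\abs{E})$ is realisable with bounded depth and degree $p^{o(1)}$.

Let $i\in\{1,2\}$. Let $\psi_i=\sum\pm1_k$, summed over the $p$ lines $k\neq a_i$ through $0$, with signs adding up to $1$. Then $\psi_i$ is $\pm1$ on its support $P\setminus a_i^\circ$, and has spectrum $p^2(1-1_{\hat a_i^\circ})$. Let $\theta_i=\sum\pm1_k$, summed over the $p-r$ lines $k\neq a_i,k_1,\dots,k_r$, with signs adding up to $0$. Define
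\[
\phi_{i,c}=s_c\theta_i+\sum_b\tau_{cb}1_{k_b},\qquad
W_i=\sum_{b,c}\tau_{bc}\,1_{\ell_b}\otimes1_{\ell_c}\otimes\psi_i
+\sum_c1_{\ell_c}\otimes1_{\ell_c}\otimes\phi_{i,c}.
\]

Write $W_i=\sum w(b,c,k)1_{\ell_b\times\ell_c\times k}$, where $k\neq a_i$. The coefficient $w(b,c,k)$ is $0$ if $b=c$ and $k=k_c$, and $\pm1$ otherwise. Its partial sums are as follows.
\begin{itemize}
\item Summing over $b$ gives the coefficient of $1_k$ in $\phi_{i,c}$, and summing over $c$ gives that in $\phi_{i,b}$.
\item Summing over $k$ gives $\tau_{bc}$.
\item Summing over $b$ and $c$ gives the coefficient of $1_k$ in $\theta_i$.
\item Summing over $k$ and at least one further index gives $0$.
\end{itemize}
The value of $W_i$ at a point of $\La\times\La\times(P\setminus a_i^\circ)$ is the partial sum over those indices whose coordinate is zero. The same rule describes $\hat W_i/(mp)$ on $\hat G$. Hence $W_i$ is $\pm1$ on its support
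\[
\big(\La\times\La\times(P\setminus a_i^\circ)\big)\setminus\textstyle\bigcup L_c,
\]
and its spectrum is $\abs{G}$ on
$\big(\hat\La\times\hat\La\times(\hat P\setminus\hat a_i^\circ)\big)\setminus\bigcup L_c^\perp$
and $0$ elsewhere.

Finally, a \emph{blank} is a set $\{x\}\times V\times E$, where $E$ is a cell. Each blank will be filled with a tile $1_{\{x\}}\otimes\chi\otimes[E]$, the character $\chi\in\hat\Omega$ being chosen in Step~3.

\smallskip
\textsc{Step 2}: \emph{The tilings.}
Over $\La$ in the first coordinate, we use the following with $i=1$ in $m$ of the tilings, and with $i=2$ in the other $m$. Take the tile $W_i$ and, for each $x\in\La$, the tile $1_{\{x\}}\otimes\beta\otimes[P\setminus a_i^\circ]$ and the blank $\{x\}\times V\times a_i^\circ$.

The remaining set $\Omega\times V\times P$ is tiled in one of three ways.
\begin{itemize}
\item[(a)] For each $\chi\in\hat\La$ and $i\in\{1,2\}$, one tiling uses $\beta\otimes\chi\otimes\psi_i$ and the blanks $\{x\}\times V\times a_i^\circ$ with $x\in\Omega$.
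\item[(b)] A further $2\omega-m$ tilings use the four blanks over each $x\in\Omega$.
\item[(c)] The last $m$ tilings are as in (b), with one change. For each $\chi\in\hat\La$ pick a different point $x\in\Omega$, and replace the two blanks $\{x\}\times V\times a_i^\circ$ by the tile $1_{\{x\}}\otimes\chi\otimes(1_{a_1}-1_{a_2})$.
\end{itemize}
This is possible because $\la\leq m/2\leq\omega$, and it accounts for $2\la+2\omega=2m$ tilings.

\smallskip
\textsc{Step 3}: \emph{The total spectrum.}
We add all the spectra at a point $(\xi,\chi,\zeta)\in\hat G$.

First let $\chi\in\hat\La$. Blanks and tiles with middle factor $\beta$ contribute nothing. Put $y=1_{\hat a_1^\circ}(\zeta)+1_{\hat a_2^\circ}(\zeta)$. The new tiles in (c) contribute $m\cdot m^2p^2y=m\abs{G}y$. If $\xi\in\hat\Omega$, the tiles in (a) contribute $m\abs{G}(2-y)$, and the $W_i$ contribute nothing. If $\xi\in\hat\La$, these roles are reversed, except that the $W_i$ also vanish on $\bigcup L_c^\perp$, where $y=0$. So the total is $0$ on $\bigcup L_c^\perp$ and $2m\abs{G}$ elsewhere.

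Now let $\chi\in\hat\Omega$. Only blanks and tiles with middle factor $\beta$ contribute. The latter give $2m\la\cdot m(p^2-p+1)$. There are $2\omega^2$ blanks with $E=\{0\}$, and equally many with $E=(\F_p^*)^2$. The number of blanks with $E=a_1^\circ$ or $E=a_2^\circ$ is
\[
2m\la+2\la\omega+4\omega^2-2m\la=(2\la+4\omega)\,\omega .
\]
All three numbers are multiples of $\omega$, so we can distribute the characters in $\hat\Omega$ equally over the blanks of each kind. The blanks then contribute
\[
m^2\big(2\omega+2\omega(p-1)^2+(2\la+4\omega)(p-1)\big)=2m^2\big(\omega p^2+\la(p-1)\big).
\]
The total is $2m^2(\omega+\la)p^2=2m\abs{G}$, as required.
\end{proof}

\begin{corollary}\label{Cor_frame}
Fix $\delta>0$, and let $X$ be sufficiently large. Suppose that $N\leq4X$ is divisible by a power of two exceeding $X^\delta$. Then $N$ is a Hadamard order. Moreover, with $r$ and $q$ fixed as above, for each prime $p$ with $r<p\leq X$ some net of order $q^2p$ has a frame of block size $N$.
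\end{corollary}

The first assertion is known; see \cite[Section~3]{Young}.

\begin{proof}
Let $F$ realise $(E,\Phi)$ with depth $k$ and degree $\rho$, and let $H$ be a Hadamard matrix whose order $h$ is divisible by $\rho$. Put
\[
B=\big((F(x-y)\otimes I_{h/\rho})H\big)_{x,y\in G\times\Z_2^k},
\]
and view this as a matrix of blocks of size $2^kh$ indexed by $G$. A block is a sign matrix if the difference of its indices lies in $E$, and is zero otherwise. Both $BB^t$ and $B^tB$ act on the component of $\xi\in\hat G$ as the scalar $2^kh\,\Phi(\xi)$.

For the first assertion, take the profile $(\Z_m,m)$, where $m$ is the odd part of $N$, and let $H$ be a Sylvester matrix. For the second, take \eqref{Eq_target} and $h=N/2^k$, which is a Hadamard order by the first assertion for $\delta/2$. In both cases $2^k\rho\leq X^{o(1)}$, so $\rho$ divides $h$.
\end{proof}

\section{Two lemmas from number theory}\label{Sec_nt}

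The exceptional set in Theorem~\ref{Thm_main} comes entirely from this section.

\begin{lemma}\label{Lem_div}
Fix a positive integer $W$. Let $P>W$, let $h\leq P$ be a positive multiple of $W$, and let $V\geq P^4$. All but $O_W(V\log P/h)$ positive integers $v\leq V$ can be written as
\[
v=pu+i,\qquad p\in(P,2P]\text{ prime},\quad u\equiv1\ (\mathrm{mod}\ W),\quad1\leq i\leq h .
\]
\end{lemma}

\begin{proof}
Fix the class of $v$ modulo $W$. A given $p$ works precisely when $v$ lies in one of $h/W$ classes modulo $p$. Let $R(v)$ count the $p$ that work, and put $\mu=\sum_ph/(Wp)\gg h/\log P$. By the Chinese remainder theorem, $\sum_v(R(v)-\mu)^2\ll V\mu+P^4$. Hence $R(v)=0$ for at most $O(V/\mu)$ values of $v$; this is trivial if $\mu<1$.
\end{proof}

The next lemma follows by a standard argument going back to Selberg.

\begin{lemma}\label{Lem_primes}
Let $g$ be a power of two with $4\leq g\leq X^{1/100}$. For odd $a$ modulo $g$, let $\mathcal E_a$ be the set of real $y\in[X,3X]$ such that $(y,y+X^{0.45}]$ contains no prime congruent to $a$ modulo $g$. Then, for every $A$,
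\[
\sum_a\meas\mathcal E_a\ll_A gX\log^{-A}X .
\]
\end{lemma}

\begin{proof}
Put $\theta=\frac13X^{-0.55}$ and $T=X^{0.6}$. For $\chi$ modulo $g$, let $\varrho$ run over the zeros of $L(s,\chi)$ with $\operatorname{Re}\varrho>0$ and $\abs{\operatorname{Im}\varrho}\leq T$. Set
\[
Z_\chi(y)=\sum_\varrho c_\varrho y^\varrho,\qquad c_\varrho=\int_1^{1+\theta}t^{\varrho-1}\,\mathrm dt,\qquad\abs{c_\varrho}\leq\theta .
\]
Apply the explicit formula \cite[Chapter~5]{IK} to $(y,y+\theta y]$. For $y\in\mathcal E_a$ it gives
\[
\Big|\sum_\chi\bar\chi(a)Z_\chi(y)\Big|\geq\theta y-O(gX^{0.41})\geq\tfrac12\theta X .
\]
Each $L(s,\chi)$ has $O(\log X)$ zeros per unit height, so
\[
\int_X^{3X}\abs{Z_\chi(y)}^2\,\mathrm dy\ll\theta^2X\log^2X\sum_\varrho X^{2\operatorname{Re}\varrho}.
\]
By orthogonality of characters we obtain
\[
\sum_a\meas\mathcal E_a\ll gX\log^2X\sum_\chi\sum_\varrho X^{-2(1-\operatorname{Re}\varrho)} .
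\]

For $\sigma\geq\frac12$, the number of pairs $(\chi,\varrho)$ with $\operatorname{Re}\varrho\geq\sigma$ is $\ll(gT)^{5(1-\sigma)/2}\log^{14}X$ by \cite[Theorem~12.1]{Montgomery}, and $(gT)^{5/2}\leq X^{1.6}$. The $O(gT\log X)$ zeros with $\operatorname{Re}\varrho<\frac12$ are negligible. Since $g$ is a power of two, \cite[Theorem~2]{Iwaniec} gives $1-\operatorname{Re}\varrho\gg(\log X\log\log X)^{-3/4}$, except possibly for a real zero of a real character. Such a character has conductor at most $8$, so the exception does not arise for large $X$. The double sum is therefore $\ll\exp(-\log^{1/5}X)$.
\end{proof}

\section{Proof of Theorem~\ref{Thm_main}}\label{Sec_proof}

A \emph{seed} is a core $(S,Y,Z)$ with $S$ balanced whose order is a Hadamard order $K\geq4$. By Lemma~\ref{Lem_lattice}, a seed is an $r$-system of defect $0$ for some $r$. We first show that a seed leads to almost all orders in one class modulo $8$, and then find seeds for all eight classes.

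\subsection{From one order to almost all orders}

In this subsection we fix a seed of order $K$, width $j$ and error $\eps\leq\frac14$, its number $r$ of summands, and a power of two $q\geq2r$. Implied constants may depend on these data. Let $X\to\infty$, and let $g$ be the largest power of $4$ not exceeding $X^{1/1000}$. Corollary~\ref{Cor_frame} applies to all multiples of $g$ up to $4X$.

\begin{proposition}\label{Prop_near}
For all but $O(X^{0.98})$ integers $n\in[X,2X]$ there is an $r$-system of width $j$, error at most $\eps+o(1)$ and defect $o(1)$, whose order $N$ satisfies
\[
g\mid N,\qquad N\equiv n-j\ (\mathrm{mod}\ 2q-1),\qquad X^{0.46}\leq n-4q^2N\leq2X^{0.46}.
\]
\end{proposition}

\begin{proof}
Let $W$ be the product of the primes up to $q^{4000}$. Put $\Gamma=4q^8Kg^3$ and $P=X^{1/10}$, and let $h\asymp X^{1/40}$ be a multiple of $W$. Apply Lemma~\ref{Lem_div} to $v=\lfloor(n/\Gamma)^{1/2}\rfloor$ with $V=(2X/\Gamma)^{1/2}$. Each $v$ arises from $O(X/V)$ integers $n$. So, with $O(X^{0.98})$ exceptions, there are a prime $p\asymp P$ and an integer $u\equiv1\pmod W$ such that
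\begin{equation}\label{Eq_gap}
(\Gamma X)^{1/2}\ll n-\Gamma p^2u^2\ll h(\Gamma X)^{1/2}.
\end{equation}

Let $u$ have $k$ prime factors, counted with multiplicity. All of them exceed $q^{4000}$, so $q^{4k}\leq u^{1/1000}\leq4g$. Using Lemma~\ref{Lem_inflate} with \eqref{Eq_binary}, multiply the order of the seed by $g^3/q^{4k}$, which is a power of $4$ divisible by $g$. Then inflate once for each prime factor of $u$, using Corollary~\ref{Cor_frame}. This gives an $r$-system of order $N_0=Kg^3u^2$ with error at most $\eps$ and defect $0$.

Next apply Lemma~\ref{Lem_shift} with $b_1=b$ a multiple of $g$ and all other $b_\nu=0$. Then inflate once more, using the prime $p$. The resulting order is
\[
N=q^4p^2\big(q^2N_0+2(q-1)b\big),
\]
so that $4q^2N=\Gamma p^2u^2+8q^6(q-1)p^2b$. Increasing $b$ by $g$ increases $N$ by a number that is $O(X^{0.21})$ and coprime to $2q-1$. By \eqref{Eq_gap}, the three conditions on $N$ can thus be met with $0\leq b\ll h(\Gamma X)^{1/2}/p^2$. Since $N_0\asymp X/p^2$, the final defect and the increase in the error are both
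\[
\ll\sqrt p\,\frac{b+j}{\sqrt{N_0}}\ll\frac{h\sqrt\Gamma}{\sqrt p}\ll X^{-1/50}.\qedhere
\]
\end{proof}

\begin{proposition}\label{Prop_class}
For all but $O_A(X\log^{-A}X)$ integers $n\in[X,2X]$ with $n\equiv j\pmod8$, there is a sign matrix $M$ of order $n$ with $\dist_d(M;n)\leq\eps+o(1)$.
\end{proposition}

\begin{proof}
Take $N$ from Proposition~\ref{Prop_near}. Since $4q^2\equiv1\pmod{2q-1}$ and $8\mid n-j$, we have
\[
n-j=4q^2N+2(2q-1)b,\qquad 4\mid b,\qquad b\asymp X^{0.46}.
\]
The class $a$ of $b-1$ modulo $g$ determines, and is determined by, the class of $n$ modulo $2g$. The number $y=(n-j)/(4q^2)$ lies in $[N,N+b/4]$.

Suppose that $(y,y+b/2]$ contains no prime in the class $a$. Then $[y,y+g/(2q^2))$ is contained in the set $\mathcal E_a$ of Lemma~\ref{Lem_primes}, taken with $X/(5q^2)$ in place of $X$. For fixed $a$ these intervals are disjoint. So this happens for only $O_A(X\log^{-A}X)$ integers $n$.

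For the other $n$, let $\ell$ be such a prime, and put $b_1=\ell+1-N$ and $b_2=b-b_1$. Both are non-negative. Since $\ell\equiv3\pmod4$, the number $N+b_1$ is a Hadamard order by Paley's theorem \cite{Paley}. So are $N+b_2$ and $N$, being multiples of $g$. Lemma~\ref{Lem_shift}, with $2q$ in place of $q$ and all other $b_\nu=0$, gives a core of order $n-j$, width $j$ and error at most $\eps+o(1)$. Fill its $j\times j$ corner with ones and use \eqref{Eq_dist}.
\end{proof}

\subsection{Seeds}

\begin{proposition}\label{Prop_seeds}
For each $d$ and each $\eps>0$ there is a seed of error at most $\eps$ whose width is congruent to $d$ modulo $8$.
\end{proposition}

\begin{proof}
\textsc{Case} $d=0$. Take a Hadamard matrix of order $4$, with $j=0$.

\smallskip
\textsc{Case} $d=2$. Let $H$ be a symmetric Hadamard matrix of order $2$. Take $S=J_2\otimes H$, $Y=(1,-1)^t\otimes H$ and $Z=Y^t$. Then $S$ is balanced, $SS^t$ has eigenvalues $8,8,0,0$, and $SY=S^tY=0$, $Y^tY=4I$. So the error is $0$.

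\smallskip
\textsc{Case} $d=3$. Let $Q$ be the matrix of Legendre symbols $\big(\frac{x-y}7\big)$, so that $Q^t=-Q$, $Q\one=0$ and $QQ^t=7I-J$. Put
\[
S=Q\otimes(J_4-2I_4)+I_7\otimes J_4 .
\]
This sign matrix has the Hadamard order $28$, and all its row and column products are $1$. Moreover,
\[
SS^t=28I-4J_7\otimes I_4+4I_7\otimes J_4
\]
has eigenvalues $44$, $16$, $28$ and $0$, with multiplicities $6$, $1$, $18$ and $3$. Let $Y=\one_7\otimes Y_0$, where $Y_0$ consists of three orthogonal sign vectors of length $4$ with sum zero, and let $Z=Y^t$. Then $SY=S^tY=0$ and $Y^tY=28I$. As $44/28=11/7$ and $16/28=4/7$, the error is $0$.

\smallskip
\textsc{Case} $d=1$. We use a version of Brouwer's matrices \cite{Brouwer}, arranged so that a balanced core can be cut out. Let $\gamma$ be a large power of two. By Linnik's theorem \cite[Chapter~18]{IK} there is a prime $\ell\equiv-1\pmod{\gamma^4}$ with $\ell\leq\gamma^{O(1)}$. By Corollary~\ref{Cor_frame}, all multiples of $\gamma$ up to $4\ell^2$ are Hadamard orders.

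Let $H$, of order $2\ell+2$, be the Kronecker product of the Sylvester matrix of order $\gamma^2$ and a normalised Hadamard matrix. Then $H$ has $\gamma^2$ columns that form a group under pointwise multiplication, and likewise $\gamma^2$ rows. Choose $c\neq\one$ in the group of columns, and delete the columns $\one$ and $c$. Let $H_-$ consist of the $\ell+1$ rows in which $c$ is $-1$. Let $H_+$ consist of the $\ell$ rows, other than the all-ones row, in which $c$ is $1$. Then
\begin{gather*}
H_\pm H_\pm^t=(2\ell+2)I-2J,\qquad H_+H_-^t=0,\\
H_+\one=-2\cdot\one,\qquad\one^tH_+=-\one^t,\qquad H_-\one=0,\qquad\one^tH_-=0 .
\end{gather*}

We build a matrix with $\ell+1$ blocks of $2\ell$ columns, one for each parallel class of lines in $\F_\ell^2$. In each class, label the lines bijectively by the rows of $H_+$. Each point of $\F_\ell^2$ gives a row of the first kind, which consists of the labels of the lines through that point. The rows of the second kind are those of $C\otimes H_--I\otimes J$, where $C$ is Paley's conference matrix of order $\ell+1$. Rows of the same kind are orthogonal, and rows of different kinds have inner product $2$. Append a column that is $1$ on the first kind and $-1$ on the second. The result $M$ is a square sign matrix of order $n_0=2\ell(\ell+1)+1$ with
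\[
MM^t=(n_0-1)I+J .
\]
Hence $\dist_1(M;n_0-1)=O(1/n_0)$. All inner products of rows are congruent to $n_0$ modulo $4$, and all column sums equal $-(2\ell+1)$. So $M$ is balanced.

As border columns take the appended column and $\gamma$ columns of the first block that come from the group of columns and have product $c$. The product of these $\gamma+1$ columns is $1$ in all but $\ell+1$ rows. As border rows take $\gamma+1$ points on a line of the first class. In each other class these points lie on distinct lines. Since $H_+$ contains the non-identity elements of a group of $\gamma^2/2$ rows, we may choose the labels of those lines to have pointwise product $1$. The product of the border rows is then $1$ in all but $2\ell$ columns.

The remaining submatrix has the Hadamard order $2\ell(\ell+1)-\gamma$. By Lemma~\ref{Lem_flip} it can be balanced by negating $O(\ell)$ entries. By \eqref{Eq_dist} we obtain a seed of width $\gamma+1$ and error $O((\gamma+\sqrt\ell)/\ell)$, which tends to $0$ as $\gamma\to\infty$.
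\end{proof}

\begin{proposition}\label{Prop_four}
Suppose there is a seed of width $j$ and error $\eps\leq\frac14$. Then for each $\eps'>\eps$ there is a seed of error at most $\eps'$ whose width is congruent to $j+4$ modulo $8$.
\end{proposition}

\begin{proof}
Let $X$ be large. There are $\gg X/\log X$ integers $n\in[X,2X]$ such that $n-1$ is a prime congruent to $3$ modulo $8$. Choose one to which Proposition~\ref{Prop_near} applies. It is a Hadamard order, and $n\equiv4\pmod8$.

Apply Lemma~\ref{Lem_shift}, with $2q$ in place of $q$, to the system given by that proposition. Take $b_1$ to be the least multiple of $g$ for which the new order $N'$ exceeds $n$, and take all other $b_\nu=0$. The new system has error at most $\eps+o(1)$ and defect $\eta=o(1)$. Also $b_1\asymp X^{0.46}$, and $t:=N'-n$ satisfies $t=O(g)$ and $t\equiv4\pmod8$.

The matrix $S'=\sum A'_i$ is nearly balanced. Indeed, $\|A'_iA_i'^t-N'I\|\leq3\eta N'$, and two rows with different products have inner product congruent to $2$ modulo $4$. So all but $O(\eta^2N')$ row products of $A_i'$ are equal. If $r$ signs add up to $\pm1$, their sum is $(-1)^{(r-1)/2}$ times their product. Hence all but $o(N')$ row products of $S'$ are equal. The same holds for columns.

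In the notation of Lemma~\ref{Lem_shift}, choose two columns of $X_1$ and $t/2$ columns of $Y_1$. They index $t$ columns of $S'$, whose pointwise product is $\one$ because $t/2$ is even. Choose $t$ rows in the same way. Move these rows and columns into the border, and set the enlarged corner to zero. The remaining row and column products do not change, so the remaining matrix of order $n$ can be balanced by negating $o(n)$ entries. By \eqref{Eq_dist} we obtain a seed of width $j+t$ and error at most $\eps+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
Fix $d$ and a small $\eps>0$. Propositions~\ref{Prop_seeds} and~\ref{Prop_four} give seeds of error at most $\eps$ with widths congruent to $d$ and to $d+4$ modulo $8$. By Proposition~\ref{Prop_class} and Lemma~\ref{Lem_det}, there is an absolute constant $C$ such that $\DD(n)\geq(\kappa_d-C\eps)n^{n/2}$ for all but $O_{\eps,A}(X\log^{-A}X)$ integers $n\equiv d\pmod4$ in $[X,2X]$. Summation over dyadic intervals proves the first assertion. The second follows from Table~\ref{Table_bounds} on letting $\eps$ tend to $0$ sufficiently slowly.
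\end{proof}

\section{Discussion}\label{Sec_disc}

\subsection{The exceptional set}

We expect that $\DD(n)\sim\kappa_dn^{n/2}$ holds without exceptions. Our proof would give this if Lemmas~\ref{Lem_div} and~\ref{Lem_primes} had no exceptions in the ranges where we use them. For the second lemma this would mean primes in every interval of length $X^{0.45}$, which is not known even under the Riemann hypothesis. The first lemma is needed because inflation by a net of order $u$ multiplies the defect by $\sqrt{ru}$. It would become unnecessary if the defect could be restored to zero after shifting, with $r$ kept bounded.

\subsection{Rate of convergence}

Two of our steps produce seeds of positive error: the case $d=1$ of Proposition~\ref{Prop_seeds}, and Proposition~\ref{Prop_four}. In both, the number $r$ of summands grows as the error decreases, and we have not extracted a rate of convergence. It would be interesting to know whether $\DD(n)=(\kappa_d+O(n^{-\delta}))\,n^{n/2}$ for some $\delta>0$ and almost all $n$.

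\end{document}
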